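# Cantor spectrum diagonals in simple nuclear C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a unital, simple, separable, nuclear C\*-algebra has a C\*-diagonal with Cantor spectrum if and only if it is $\mathcal Z$-stable, satisfies the UCT and has real rank zero. Every such algebra is the C\*-algebra of an étale equivalence relation on the Cantor set, with no twist. This includes $\mathcal O_\infty$ and all other unital UCT Kirchberg algebras. The diagonal is never unique: there are always continuum many conjugacy classes. In the CAR algebra, and in every infinite-dimensional simple unital AF algebra, there are continuum many of each positive diagonal dimension.

## 1. Introduction

Call a C\*-diagonal with Cantor spectrum a *Cantor diagonal*. Call a C\*-algebra *classifiable* if it is unital, simple, separable, nuclear and $\mathcal Z$-stable, and satisfies the UCT. Kopsacheilis and Winter [KW] showed that the CAR algebra has a Cantor diagonal that is not conjugate to the standard one. Behind their work lie two general questions. Which simple nuclear C\*-algebras have a Cantor diagonal? How many do they have? We answer both.

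### Previous results

*Stably finite algebras.* Putnam [P2] constructed Cantor diagonals in the stably finite classifiable algebras of real rank zero with torsion-free K-theory. Particular torsion groups have also been realised over the Cantor set; see [ALT] and [KW]. Li [Li] showed that every stably finite classifiable algebra has a diagonal, but in general his models have twists and spectra of positive dimension. Deeley, Putnam and Strung [DPS] obtained many untwisted models with torsion, again on spaces of positive dimension.

*Kirchberg algebras.* Cantor diagonals were known in certain crossed products (for example [Su]), in $\mathcal O_2$ [SW], and in $\mathcal O_n$ for finite $n$ [ES1]. The case of $\mathcal O_\infty$ is recorded as open in [KW]. Evington and Sibbel [ES2] recently proved that every UCT Kirchberg algebra has a diagonal. Its spectrum is finite-dimensional but is not a Cantor set.

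*Obstructions.* Elek and Timár [ET] proved that a minimal, principal, amenable étale groupoid on the Cantor set is almost finite or purely infinite. Together with earlier work, including [MW] and [ABBL], this shows that its untwisted C\*-algebra is classifiable and has real rank zero.

*Non-uniqueness.* The paper [KW] gives countably many Cantor diagonals in the CAR algebra, one for each value of the diagonal dimension of [LLW]. As explained there, entropy distinguishes uncountably many in the crossed product of a Cantor minimal $\mathbb Z$-system.

### New results

**Theorem A.** *For a unital, simple, separable, nuclear C\*-algebra $A$, the following are equivalent.*

1. *$A$ has a Cantor diagonal.*
2. *$A\cong C^*_r(\mathcal G)$ for a minimal, principal, amenable étale groupoid $\mathcal G$ on the Cantor set.*
3. *$A$ is $\mathcal Z$-stable, satisfies the UCT and has real rank zero.*

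In particular, every unital UCT Kirchberg algebra has a Cantor diagonal. Theorem A also settles, for real rank zero, the question whether classifiable algebras have untwisted groupoid models [STW, Problem XLIII]. Corollary 8.1 gives the non-unital version.

**Theorem B.** *Let $A$ satisfy these conditions. There are Cantor diagonals $D_\omega\subset A$, indexed by $\omega\in\{2,3\}^{\mathbb N}$, such that:*

1. *$D_\omega$ and $D_{\omega'}$ are conjugate whenever $\omega$ and $\omega'$ eventually agree;*
2. *each $D_\omega$ is conjugate to $D_{\omega'}$ for only countably many $\omega'$;*
3. *their groupoids are untwisted and have $H_0\cong K_0(A)$, $H_1\cong K_1(A)$ and $H_k=0$ for $k\ge2$.*

*Hence $A$ has continuum many conjugacy classes of Cantor diagonals, and no real-valued Borel function of $\omega$ is a complete conjugacy invariant for this family.*

**Theorem C.** *Suppose in addition that $A$ is stably finite and has torsion-free K-theory; for example, let $A$ be a UHF algebra. For every $d\in\{1,2,\dots,\infty\}$, the diagonals in Theorem B can all be chosen to have diagonal dimension exactly $d$.*

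### Method

The main work is the implication (3)⇒(2). We prescribe groupoid homology in three steps and pass to K-theory at the end.

- Section 5 builds a principal model for $\mathcal O_\infty$. We remove isotropy by making it move an extra coordinate, an idea from [SW, ES1]. We do so gradually along an inductive limit, using cycles of coprime lengths, so that the homology does not change.
- Section 6 prescribes $H_1$ by placing solvable Baumslag–Solitar groups at the vertices of a Bratteli diagram. Our limits are a variant of those in [Li] in which the connecting maps may kill isotropy, as wreath recursions do [Ne].
- Section 7 prescribes $H_0$ by adjoining partial homeomorphisms that each have one singular point. This is in the spirit of [P2] and [ALT]. The computation is a homological form of Putnam's excision [P1, M3].

The recent preprint [ET] is used only for (1)⇒(3). The recent preprint [AB] is used only for the upper bound in Theorem C.

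## 2. Conventions and quoted results

Groupoids are second countable, Hausdorff and étale, with compact totally disconnected unit space. Bisections are compact and open. A *Cantor relation* is a minimal, principal, amenable groupoid whose unit space is a Cantor set.

Let $\mathcal G$ have unit space $X$. For clopen sets, write $U\sim V$ if some bisection has source $U$ and range $V$. Write $U\precsim V$ if $U$ is equivalent to a subset of $V$. Let $M(\mathcal G)$ be the set of invariant probability measures. We call $\mathcal G$ *purely infinite* if $X$ is a Cantor set and $X\precsim V$ for every nonempty clopen $V$. This implies minimality.

The homology $H_*(\mathcal G)$ is that of the complex $C_c(\mathcal G^{(k)},\mathbb Z)$, where $\mathcal G^{(k)}$ is the space of composable $k$-tuples [M1]. Let $S(\mathcal G)$ be the semigroup of equivalence classes of nonempty compact open subsets of $X\times\mathbb N$, under disjoint union. Its Grothendieck group is $H_0(\mathcal G)$.

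**Lemma 2.1.** *If $\mathcal G$ is purely infinite, then $S(\mathcal G)\to H_0(\mathcal G)$ is bijective, and $\mathcal G\times\mathcal H$ is purely infinite for every minimal $\mathcal H$.*

*Proof.* Every nonempty clopen set contains arbitrarily many disjoint copies of $X$. So $a+c=b$ has a solution $c\in S(\mathcal G)$ for all $a,b\in S(\mathcal G)$. A commutative semigroup with this property is a group, which proves the first claim.

For the second, let $U\times V$ be a nonempty clopen rectangle. Partition $\mathcal H^{(0)}$ into clopen sets $V_1,\dots,V_k\precsim V$. Move the sets $X\times V_i$ into $U\times V$ using $k$ disjoint copies of $X$ in $U$. ∎

We use the following results.

**(Q1) Diagonals** [Ku, Re]. A Cantor diagonal in a separable unital C\*-algebra is the same as a pair $C(X)\subset C^*_r(\mathcal G,\Sigma)$, where $\mathcal G$ is principal on a Cantor set $X$ and $\Sigma$ is a twist. The pair determines $\mathcal G$ up to isomorphism. The algebra is simple if and only if $\mathcal G$ is minimal. It is nuclear if and only if $\mathcal G$ is amenable [Ta], and then it satisfies the UCT [BL]. Its tracial states are the states $\mu\circ E$, where $\mu\in M(\mathcal G)$ and $E$ is the expectation onto $C(X)$.

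**(Q2) Classification** (see [CGSTW]). Classifiable algebras are determined by $K_0$, $[1]$, $K_1$, the trace simplex $T$ and the pairing $\rho:K_0\to\operatorname{Aff}T$. If $T(A)=\emptyset$, then $A$ is purely infinite. If $T(A)\neq\emptyset$, then $A$ is stably finite, and it has real rank zero exactly when $\rho$ has uniformly dense range [Rø, Theorem 7.2]. Every unital UCT Kirchberg algebra is classifiable and has real rank zero.

**(Q3) $\mathcal Z$-stability** [HO, Theorem 4.1]. Let $A\ne\mathbb C$ be unital, simple, separable and nuclear. Suppose that for every $n$, every nonzero $a\in A_+$, every finite $F\subset A$ and every $\varepsilon>0$, there is a completely positive contractive order zero map $\psi:M_n\to A$ such that $1-\psi(1)\precsim a$ and $\|[\psi(x),b]\|<\varepsilon$ for $b\in F$ and $\|x\|\le1$. Then $A$ is $\mathcal Z$-stable.

**(Q4) Homology and K-theory.** Let $\mathcal G$ be principal and amenable, with $H_k(\mathcal G)=0$ for $k\geq2$. Then $K_1(C_r^*(\mathcal G))\cong H_1(\mathcal G)$, and $[U]\mapsto[1_U]$ is an isomorphism $H_0(\mathcal G)\to K_0(C_r^*(\mathcal G))$.

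Indeed, the spectral sequence $H_p(\mathcal G,K_q(\mathbb C))\Rightarrow K_{p+q}(C^*_r(\mathcal G))$ of [PY] applies by [Tu], and it degenerates. Its edge map in degree zero is the stated map; see [BDGW, Section 4].

**(Q5) Künneth formula** [M2, Theorem 2.4]. Call $\mathcal G$ *acyclic* if $H_0(\mathcal G)=\mathbb Z[X]\cong\mathbb Z$ and $H_k(\mathcal G)=0$ for $k\ge1$. In that case the cross product with the class $[X]$ is an isomorphism $H_*(\mathcal H)\to H_*(\mathcal G\times\mathcal H)$ for every $\mathcal H$.

**(Q6) Dichotomy** [ET, Theorem 1]. A Cantor relation with no invariant probability measure is purely infinite. One with such a measure is *almost finite*: for every compact $C\subset\mathcal G$ and $\varepsilon>0$, there is a compact open subgroupoid $\mathcal K\supset X$ with $|C\mathcal Kx\setminus\mathcal Kx|<\varepsilon|\mathcal Kx|$ for all $x\in X$.

## 3. Regularity

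The criterion in this section serves both directions of Theorem A. Its proof follows the pattern of [Ke, MW], but allows twists. A *tower* is a finite family of disjoint, mutually equivalent clopen sets.

**Lemma 3.1.** *Let $\mathcal G$ be a Cantor relation, $Z$ a nonempty clopen set, $n\ge1$ and $\delta>0$. There are disjoint, mutually equivalent clopen sets $Z_1,\dots,Z_n\subset Z$ with $\mu(Z\setminus\bigcup_i Z_i)\le\delta\mu(Z)$ for all $\mu\in M(\mathcal G)$.*

*Proof.* Every orbit meets $Z$ in an infinite set. So $Z$ contains a tower of height $L\geq n/\delta$ with nonempty base $W$. By minimality and compactness, the rest of $Z$ is a finite disjoint union of clopen sets, each equivalent to a subset of $W$. Partitioning $W$ according to these subsets partitions $Z$ into towers of height at least $L$. Distribute the levels of each tower equally among the $Z_i$, leaving fewer than $n$ over. ∎

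When $M(\mathcal G)\ne\emptyset$, put $\|U\|=\max_{\mu\in M(\mathcal G)}\mu(U)$ for clopen $U$.

**Proposition 3.2.** *Let $\Sigma$ be a twist over a Cantor relation $\mathcal G$. Suppose that $\mathcal G$ is purely infinite, or that $M(\mathcal G)\neq\emptyset$ and the following hold.*

- *(a) For every compact open $C\subset\mathcal G$ and $\varepsilon>0$, there is a compact open subgroupoid $\mathcal K\supset X$ with $\|s(C\setminus\mathcal K)\|<\varepsilon$.*
- *(b) For every nonempty clopen $V$, there is $\delta>0$ such that $U\precsim V$ whenever $U$ is clopen and $\|U\|<\delta$.*

*Then $A=C^*_r(\mathcal G,\Sigma)$ is classifiable and has real rank zero.*

*Proof.* By (Q1), only $\mathcal Z$-stability and real rank zero need proof. The twist is trivial over each bisection, because bisections are compact and totally disconnected. Hence equivalent clopen sets give equivalent projections.

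Let $0\ne a\in A_+$ and choose $x$ with $E(a)(x)>0$. Principality gives $\|1_Va1_V-E(a)(x)1_V\|\to0$ as the clopen set $V$ shrinks to $x$. So $1_V\precsim a$ for some nonempty clopen $V$. If $\mathcal G$ is purely infinite, then $1\precsim a$. Thus $A$ is a Kirchberg algebra and we are done.

Now assume (a) and (b). We verify (Q3). Fix $a$ and $V$ as above, and take $\delta$ from (b). We may assume that $F$ consists of contractions supported in bisections. Let $C=C^{-1}\supset X$ be a union of $M$ bisections that contains their supports. Fix an integer $L>3/\varepsilon$. By (a), choose $\mathcal K$ so that $W=s(C\setminus\mathcal K)$ satisfies $M^L\|W\|<\delta/2$. Define
$$h(x)=\min\bigl(1,\ \tfrac1L\inf\{j\ge0:x\in r(C^jW)\}\bigr).$$
This function is locally constant and vanishes on $W$, and $\|\{h<1\}\|<\delta/2$. For $b\in F$ we have $\|[h,b]\|\le1/L$, and $bh$ is supported in $\mathcal K$.

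The compact principal groupoid $\mathcal K$ is given by a partition of $X$ into towers. Choose partial isometries from each base $Z_j$ to the other levels. They identify the algebra of sections supported in $\mathcal K$ with $\bigoplus_jM_{n_j}(C(Z_j))$. Let $Q=\bigoplus_jM_{n_j}$ be the subalgebra of constant functions, with matrix units $e^j_{pq}$. After subdividing the bases, we have $h\in Q$ and $\operatorname{dist}(bh,Q)<1/L$ for $b\in F$.

Lemma 3.1, applied to each $Z_j$ with tolerance $\delta/2$, gives \*-homomorphisms $\sigma_j:M_n\to e^j_{11}Ae^j_{11}$. Put
$$\sigma(x)=\sum_{j,p}e^j_{p1}\sigma_j(x)e^j_{1p}.$$
This \*-homomorphism commutes with $Q$. Moreover $1-\sigma(1)=1_{U}$ for a clopen set with $\|U\|\le\delta/2$.

The map $\psi=h\sigma$ is completely positive, contractive and of order zero. The function $1-\psi(1)$ is supported in $U\cup\{h<1\}$, so $1-\psi(1)\precsim1_V\precsim a$. For $b\in F$ and $\|x\|\le1$,
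$$b\psi(x)=bh\,\sigma(x)\approx_{2/L}\sigma(x)\,bh\approx_{1/L}\psi(x)b.$$
Hence $A$ is $\mathcal Z$-stable.

All traces factor through $E$, so the functions $\mu\mapsto\mu(Z)$, for $Z$ clopen, span a dense subspace of $\operatorname{Aff}T(A)$. By Lemma 3.1, the closed group $\overline{\rho(K_0(A))}$ contains $\mu\mapsto\mu(Z)/n$ for all $Z$ and $n$. It is therefore all of $\operatorname{Aff}T(A)$, and (Q2) gives real rank zero. ∎

**Proof of (1)⇒(3) in Theorem A.** By (Q1), $A=C_r^*(\mathcal G,\Sigma)$ for a Cantor relation $\mathcal G$. By (Q6) and Proposition 3.2, it suffices to verify (a) and (b) when $\mathcal G$ is almost finite.

Let $C$ be a union of $M$ bisections and take $\mathcal K$ as in (Q6). At most $M|C\mathcal Kx\setminus\mathcal Kx|$ points of the $\mathcal K$-orbit of $x$ lie in $s(C\setminus\mathcal K)$. So $\|s(C\setminus\mathcal K)\|\le M\varepsilon$, which gives (a).

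By [M1, Lemma 6.7], $U\precsim V$ whenever $\mu(U)<\mu(V)$ for all $\mu\in M(\mathcal G)$. This gives (b) with $\delta=\min_\mu\mu(V)$, which is positive by minimality. ∎

## 4. Inductive limits

Let $\mathcal G$ and $\mathcal G'$ have unit spaces $X$ and $X'$. A *morphism* $\theta:\mathcal G\rightsquigarrow\mathcal G'$ consists of:

- a continuous surjection $p:X'\to X$;
- a continuous action of $\mathcal G$ on $X'$ with anchor map $p$;
- a continuous homomorphism $\theta:\mathcal G\ltimes X'\to\mathcal G'$ that is the identity on $X'$.

The last map commutes with the source maps, so it is a local homeomorphism. It need not be injective. A morphism induces a chain map: pull back from $\mathcal G^{(k)}$ to $(\mathcal G\ltimes X')^{(k)}$, then push forward along $\theta$. In degree zero it sends $[X]$ to $[X']$.

Given morphisms $\theta_n:\mathcal G_n\rightsquigarrow\mathcal G_{n+1}$, put $X=\varprojlim X_n$. Each $\mathcal G_n$ acts compatibly on all $X_m$ with $m\geq n$, and hence on $X$. We obtain homomorphisms
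$$\mathcal G_n\ltimes X\to\mathcal G_{n+1}\ltimes X,\qquad(g,x)\mapsto(\theta_n(g,x_{n+1}),x).$$
Their direct limit $\mathcal G$, with the final topology, is the *limit* of the sequence. It is a second countable étale groupoid on $X$. The maps $q_n:\mathcal G_n\ltimes X\to\mathcal G$ are local homeomorphisms whose images increase to $\mathcal G$.

**Lemma 4.1.** *Suppose that $\mathcal G$ is principal. Then it is Hausdorff and $H_*(\mathcal G)=\varinjlim H_*(\mathcal G_n)$. If all $\mathcal G_n$ are amenable, or all are purely infinite, then so is $\mathcal G$.*

*Proof.* The map $(r,s):\mathcal G\to X\times X$ is continuous and injective, so $\mathcal G$ is Hausdorff.

We claim that $C_c(\mathcal G^{(k)},\mathbb Z)=\varinjlim_nC_c((\mathcal G_n\ltimes X)^{(k)},\mathbb Z)$. Surjectivity holds because the $q_n$ are local homeomorphisms whose images exhaust $\mathcal G$. For injectivity, let a chain $f$ at stage $n$ have image zero in the limit, and let $f_m$ be its image at stage $m$. View tuples as lying over $X$ through their last source. Over each $x$ the support of $f$ is finite, so $f_m$ vanishes over $x$ for large $m$. The sets of points over which $f_m$ does not vanish are compact and decreasing, with empty intersection. Hence some $f_m$ is zero, which proves the claim.

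Also $C_c((\mathcal G_n\ltimes X)^{(k)},\mathbb Z)=\varinjlim_mC_c((\mathcal G_n\ltimes X_m)^{(k)},\mathbb Z)$. The pullbacks in $m$ commute with the pushforwards in $n$. The terms with $m=n$ are cofinal, and the statement on homology follows.

A groupoid is amenable if, for each compact set $C$ and $\varepsilon>0$, it carries a compactly supported continuous function $\xi\ge0$ with
$$\sum_{s(h)=x}\xi(h)=1\quad\text{for all units }x,\qquad\sum_{s(h)=r(g)}|\xi(hg)-\xi(h)|<\varepsilon\quad\text{for }g\in C.$$
These conditions survive pullback to $\mathcal G_n\ltimes X$ and pushforward along $q_n$. Every compact subset of $\mathcal G$ lies in the image of a compact set under some $q_n$. So amenability passes to $\mathcal G$.

Finally, every nonempty clopen subset of $X$ is the preimage of one in some $X_n$, and a subequivalence in $\mathcal G_n$ lifts to $\mathcal G$. An inverse limit of Cantor sets along surjections is a Cantor set. So pure infiniteness passes to $\mathcal G$. ∎

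## 5. A Cantor relation for $\mathcal O_\infty$

**Proposition 5.1.** *There is a purely infinite, acyclic Cantor relation $\mathcal P$.*

By Proposition 3.2, (Q4) and (Q2), we then have $C^*_r(\mathcal P)\cong\mathcal O_\infty$.

*Proof.* Let $Y$ be the set of finite and infinite words over $\mathbb N$. The sets $\alpha Y$, for finite words $\alpha$, and their complements generate a topology in which $Y$ is a Cantor set. Let
$$\mathcal E=\{(\alpha y,\ |\alpha|-|\beta|,\ \beta y)\}$$
be the usual graph groupoid of $\mathcal O_\infty$. It is amenable. It is acyclic, since the homology of a graph groupoid agrees with K-theory in degrees $0$ and $1$ and vanishes above [NO]. It is purely infinite, since every nonempty open set contains some $\alpha Y\sim Y$. The middle coordinate is a continuous homomorphism $c:\mathcal E\to\mathbb Z$, and an isotropy element $e$ with $c(e)=0$ is a unit.

By Lemma 2.1, $S(\mathcal E)=\mathbb Z$ with $[Y]=1$. The identity
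$$1=n\cdot(-1)+(n+1)\cdot1$$
therefore gives a partition of $Y$ into two towers, of heights $n$ and $n+1$. Let $u_n$ be a bisection with source and range $Y$ that permutes the levels of each tower cyclically. For $0<|j|<n$, the bisection $u_n^j$ contains no isotropy.

Define $\eta_n:\mathcal E\rightsquigarrow\mathcal E\times\mathcal E$ as follows. The anchor map $Y\times Y\to Y$ is the first projection, and
$$\eta_n\bigl(e,(s(e),y)\bigr)=\bigl(e,\ \text{the arrow of }u_n^{c(e)}\text{ with source }y\bigr).$$
The range of this arrow defines the action. Put $\mathcal G_n=\mathcal E^{2^n}$, and let $\theta_n:\mathcal G_n\rightsquigarrow\mathcal G_{n+1}$ apply $\eta_n$ in every coordinate. Let $\mathcal P$ be the limit.

To see that $\mathcal P$ is principal, suppose that $g\in\mathcal G_n$ fixes a point $x$ of the limit space. Then the image $g_m\in\mathcal G_m$ of $(g,x)$ is isotropy for every $m\ge n$. Let $e$ be a coordinate of $g$. It is also a coordinate of each $g_m$, so $g_{m+1}$ has a coordinate in $u_m^{c(e)}$. Taking $m>|c(e)|$ forces $c(e)=0$. Hence every coordinate of $g$ is a unit.

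Each $\mathcal G_n$ is amenable, purely infinite by Lemma 2.1, and acyclic by (Q5). The connecting maps preserve the class of the unit space, so they are isomorphisms on homology. Lemma 4.1 completes the proof. ∎

## 6. Prescribing $H_1$

### 6.1 Links between groups

A *link* from a group $\Gamma$ to a group $\Lambda$ is a finite $\Gamma$-set $F$ with a cocycle $c:\Gamma\times F\to\Lambda$. Thus $c(gh,f)=c(g,hf)c(h,f)$. A link induces a map $H_*(\Gamma)\to H_*(\Lambda)$ through the chain map
$$(g_1,\dots,g_k)\mapsto\sum_{f\in F}\bigl(c(g_1,g_2\cdots g_kf),\dots,c(g_k,f)\bigr).$$
On $H_0$ this is multiplication by $|F|$. On $H_1$, the abelianisation, it is $[g]\mapsto\sum_f[c(g,f)]$. A homomorphism is a link with one point.

Links are added by disjoint union. The composite of $(F,c)$ followed by $(F',c')$ is $F\times F'$, with action $g(f,f')=(gf,c(g,f)f')$ and cocycle $c'(c(g,f),f')$. The induced maps add and compose accordingly.

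For $m\ge2$ consider the solvable group
$$B_m=\langle a,t\mid tat^{-1}=a^m\rangle=\mathbb Z[1/m]\rtimes\mathbb Z.$$
The Mayer–Vietoris sequence of this HNN extension gives
$$H_1(B_m)=\mathbb Z\,t\oplus(\mathbb Z/(m-1))\,a,\qquad H_k(B_m)=0\quad(k\ge2).$$

Call $\mathbb Z$ and the nontrivial cyclic groups of prime power order *basic*. Put $\Gamma(\mathbb Z)=\mathbb Z$ and $\Gamma(\mathbb Z/p^k)=B_m$, where
$$m=\begin{cases}(1+p)^{p^{k-1}}&\text{if $p$ is odd},\\ 5^{2^{k-2}}&\text{if }p=2,\ k\ge2,\\ 3&\text{if }p^k=2.\end{cases}$$
In each case $p^k$ is the exact power of $p$ dividing $m-1$. We identify $\mathbb Z/p^k$ with the $p$-primary part of $H_1(B_m)$. It has a complement generated by $t$ and the torsion prime to $p$.

Thus each basic group $C$ is a direct summand of $H_1(\Gamma(C))$. A homomorphism $\alpha:C\to C'$ of basic groups extends by zero to $\tilde\alpha:H_1(\Gamma(C))\to H_1(\Gamma(C'))$. Call $\alpha$ *admissible* unless it is a nonzero map, in either direction, between $\mathbb Z/2$ and some $\mathbb Z/2^k$ with $k\ge2$.

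**Lemma 6.1.** *Let $\alpha:C\to C'$ be admissible and let $\Phi\subset\Gamma(C)\setminus\{1\}$ be finite. Then $\tilde\alpha$ is induced by a link on which no element of $\Phi$ has a fixed point.*

*Proof.* First ignore $\Phi$. If $\alpha=0$ or $C=\mathbb Z$, a group homomorphism induces $\tilde\alpha$. Otherwise the two groups are $B_m$ and $B_{m^k}$, in some order, for some $m$ and some $k\ge1$. Identify $B_{m^k}$ with the subgroup $\langle a,t^k\rangle$ of index $k$ in $B_m$. We have three kinds of links.

- The inclusion $B_{m^k}\to B_m$ sends $a$ to $a$.
- The coset space $B_m/B_{m^k}$ has representatives $\sigma(f)\in\{1,t^{-1},\dots,t^{1-k}\}$. With the cocycle $\sigma(gf)^{-1}g\sigma(f)$ it is a link from $B_m$ to $B_{m^k}$. On $H_1$ it sends $a$ to $(1+m+\dots+m^{k-1})a$.
- On either group, with its standard generators, take the sum of the endomorphisms $(a,t)\mapsto(a^j,t)$ and $(a,t)\mapsto(1,t^{-1})$. On $H_1$ it sends $a$ to $ja$ and $t$ to $0$. Here $j\in\mathbb Z$ is arbitrary.

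The first two give generators of the cyclic groups $\operatorname{Hom}(\mathbb Z/(m^k-1),\mathbb Z/(m-1))$ and $\operatorname{Hom}(\mathbb Z/(m-1),\mathbb Z/(m^k-1))$. Precomposing with the third realises every map on $H_1$ that kills $t$. This includes $\tilde\alpha$.

Now consider $\Phi$. For a prime $\ell\nmid m$, let $B_m$ act on $\Omega_\ell=(\mathbb Z/\ell)^2$ by
$$(z,i)(v,w)=(m^iv+z,\ w+i).$$
For the group $\mathbb Z$, use $\Omega_\ell=\mathbb Z/\ell$. When $\ell$ is large, no element of $\Phi$ has a fixed point in $\Omega_\ell$. With the cocycle $c(g,f)=g$, the set $\Omega_\ell$ is a link from $\Gamma(C)$ to itself that induces multiplication by $|\Omega_\ell|$.

Choose distinct large primes $\ell,\ell'$ and integers $j,j'$ with $j|\Omega_\ell|+j'|\Omega_{\ell'}|=1$. Follow $\Omega_\ell$ by a link inducing $j\tilde\alpha$, and follow $\Omega_{\ell'}$ by one inducing $j'\tilde\alpha$. The sum of these two composites is the required link. ∎

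**Lemma 6.2.** *Every countable abelian group $J$ is the limit of a sequence of finite direct sums $J_n$ of basic groups, such that all entries of the connecting matrices are admissible. If $J$ is torsion-free, the $J_n$ can be taken free.*

*Proof.* Let $J[2]=\{x:2x=0\}$, and let $J'$ be a complement of $J[2]\cap2J$ in this vector space. Then $J'$ embeds in the vector space $J/2J$, so it is a retract of $J$. Write $J=J'\oplus J''$. Every element of order two in $J''$ lies in $2J=2J''$.

The group $J'$ is an increasing union of finite sums of copies of $\mathbb Z/2$. It therefore suffices to write $J''$ as a limit of finitely generated groups $J''_n$ that have no summand $\mathbb Z/2$.

Start with $J''_1=0$. Given $J''_n\to J''$, let $B\subset J''$ be generated by its image and the $n$-th term of an enumeration of $J''$. Decompose $B$ into basic groups. Enlarge each summand $\langle x\rangle\cong\mathbb Z/2$ to a copy of $\mathbb Z/4$, and send the new generator to an element $y\in J''$ with $2y=x$. This gives $B\subset J''_{n+1}\to J''$, extending the inclusion of $B$. With the connecting maps $J''_n\to B\subset J''_{n+1}$, the limit is $J''$. If $J$ is torsion-free, all these groups are free. ∎

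### 6.2 Bratteli diagrams with vertex groups

Write $\operatorname{dad}$ for dynamic asymptotic dimension [GWY]. Thus $\operatorname{dad}(\mathcal G)\le d$ means the following. For every compact open $C\subset\mathcal G$, there is an open cover $U_0,\dots,U_d$ of the unit space such that each set $\{g\in C:s(g),r(g)\in U_i\}$ generates a relatively compact subgroupoid.

The *period set* of a bisection with equal source and range is the set of least periods of its periodic points.

**Proposition 6.3.** *Let $(\Delta,u)$ be a countable, noncyclic, simple dimension group with order unit. Let $J$ be a countable abelian group and let $d\in\{1,2,\dots,\infty\}$. There is a minimal AF relation $\mathcal R$ on a Cantor set $X$ with dimension group $(\Delta,u)$, and there are Cantor relations $\mathcal H_\omega$ on $X$, for $\omega\in\{2,3\}^{\mathbb N}$, which contain $\mathcal R$ as an open subgroupoid and have these properties.*

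1. *The inclusion induces an isomorphism $\Delta=H_0(\mathcal R)\to H_0(\mathcal H_\omega)$. Moreover $H_1(\mathcal H_\omega)\cong J$ and $H_k(\mathcal H_\omega)=0$ for $k\ge2$.*
2. *The set $s(\mathcal H_\omega\setminus\mathcal R)$ is null for every $\mu\in M(\mathcal R)$. Uncountably many $\mathcal R$-orbits are orbits of every $\mathcal H_\omega$.*
3. *$\mathcal H_\omega=\mathcal H_{\omega'}$ if $\omega$ and $\omega'$ eventually agree.*
4. *$\mathcal H_\omega$ has a bisection with period set $\{\omega_1\cdots\omega_n:n\ge0\}$.*
5. *If $J$ is torsion-free, then $\operatorname{dad}(\mathcal H_\omega)=d$.*

*Proof.* **Step 1: links that carry $J$.** Write $J=\varinjlim J_n$ with $J_n=\bigoplus_{i=1}^{k_n}C_{n,i}$, as in Lemma 6.2. Enumerate each group $\Gamma(C_{n,i})$. We choose links recursively in $n$.

Consider all composites of already chosen links that start at a level $j\le n$ and end at $\Gamma(C_{n,i})$, including the identity link. Evaluate their cocycles at the first $n$ elements of the starting group and at all points. Let $\Phi_{n,i}$ be the finite set of nontrivial values. By Lemma 6.1, realise each entry $C_{n,i}\to C_{n+1,i'}$ of the connecting matrix by a link on which no element of $\Phi_{n,i}$ has a fixed point.

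**Step 2: links that carry $\omega$.** Put $d_n=\min(n,d)$ and $\ell=\omega_n$. We define the *marker link* from $\mathbb Z^{d_n}$ to $\mathbb Z^{d_{n+1}}$ on the set $\{0,\dots,\ell-1\}^{d_n}\times\{\pm1\}^{d_n}$. Given $g\in\mathbb Z^{d_n}$ and a point $(b,\epsilon)$, write $g+b=b'+\ell h$ with $b'\in\{0,\dots,\ell-1\}^{d_n}$. Set
$$g(b,\epsilon)=(b',\epsilon),\qquad c(g,(b,\epsilon))=\epsilon h\in\mathbb Z^{d_n}\subset\mathbb Z^{d_{n+1}},$$
where $\epsilon$ acts by changing the signs of coordinates.

This link has at most $6^{d_n}$ points. Its map on $H_k(\mathbb Z^{d_n})=\Lambda^k\mathbb Z^{d_n}$ factors through $\sum_\epsilon\Lambda^k\epsilon$, which is zero for $k\ge1$. Also,
$$g\text{ fixes }(b,\epsilon)\iff g\in\ell\mathbb Z^{d_n},\quad\text{and then}\quad c(g,(b,\epsilon))=\epsilon g/\ell.\tag{$*$}$$
Let $b_n\ge6^{d_n}$ bound the sizes of all links that start at level $n$. We take $b_n$ independent of $\omega$.

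**Step 3: the diagram.** We need a Bratteli diagram for $(\Delta,u)$ with at least $k_n+1$ vertices at level $n$, and with at least $2b_n$ edges from each of them to each vertex at level $n+1$.

By [EHS], write $\Delta=\varinjlim\mathbb Z^{W_n}$, with $u$ represented by a strictly positive vector at level $1$. Since $\Delta$ is simple and noncyclic, we can arrange by telescoping that all entries of the $n$-th matrix $M$ are at least $2b_n(k_n+1)$. Write $M=M_0+\dots+M_{k_n}$, where all entries of each $M_i$ are at least $2b_n$.

Put $V_n=W_n\times\{0,\dots,k_n\}$, and draw $M_i(w,w')$ edges from $(w,i)$ to each $(w',i')$. The diagonal maps $\mathbb Z^{W_n}\to\mathbb Z^{V_n}$ and the maps $(M_0,\dots,M_{k_n}):\mathbb Z^{V_n}\to\mathbb Z^{W_{n+1}}$ intertwine the two systems. So the new diagram also has limit $\Delta$.

Let $F_{v,v'}$ be the set of edges from $v$ to $v'$. Choose nonempty finite sets $X_{1,v}$ whose sizes represent $u$, and put
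$$X_{n+1,v'}=\bigsqcup_{v\in V_n}X_{n,v}\times F_{v,v'},\qquad X_n=\bigsqcup_{v\in V_n}X_{n,v}.$$
The path space $X=\varprojlim X_n$ is a Cantor set. Let $\mathcal R$ be tail equivalence on it.

**Step 4: the groupoids.** Assign a group $\Gamma_v$ to each $v\in V_n$. Give $k_n$ of the vertices the groups $\Gamma(C_{n,i})$. Give one further vertex $z_n$ the group $\mathbb Z^{d_n}$. Give the rest the trivial group.

In every $F_{v,v'}$ reserve $b_n$ edges. If Step 1 or Step 2 supplies a link for the pair $(v,v')$, place it on reserved edges. Make every remaining edge *trivial*: it is fixed by $\Gamma_v$ and its cocycle is the trivial homomorphism. Now each $F_{v,v'}$ is a link from $\Gamma_v$ to $\Gamma_{v'}$. At least half of its edges are unreserved, and these are trivial for every $\omega$.

Consider the discrete amenable groupoids
$$\mathcal G_n=\bigsqcup_{v\in V_n}X_{n,v}\times\Gamma_v\times X_{n,v}.$$
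Define morphisms $\theta_n:\mathcal G_n\rightsquigarrow\mathcal G_{n+1}$ by
$$\theta_n\bigl((x',g,x),(x,f)\bigr)=\bigl((x',gf),\ c(g,f),\ (x,f)\bigr).$$
Let $\mathcal H_\omega$ be the limit. The arrows $(x',1,x)$ give an open copy of $\mathcal R$, so $\mathcal H_\omega$ is minimal. Each $\theta_n$ depends only on $\omega_n$, and the limit depends only on the tail of the sequence. This proves (3).

**Step 5: principality.** An isotropy arrow at $x\in X$ is represented by arrows $(x_m,g_m,x_m)\in\mathcal G_m$ for all $m\geq n$. Each $g_m$ fixes the next edge $f_m$ of $x$, and $g_{m+1}=c(g_m,f_m)$. We must show that some $g_m$ is trivial.

This is clear if some $f_m$ is trivial. Otherwise, either all the $f_m$ come from Step 1 or all are marker edges. In the first case $g_m\in\Phi_{m,i}\cup\{1\}$ for large $m$ and the relevant $i$. Since $g_m$ fixes $f_m$, it equals $1$. In the second case, $(*)$ shows that $g_n$ is divisible by $\omega_n\cdots\omega_m$ for all $m$, so $g_n=0$.

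By Lemma 4.1, $\mathcal H_\omega$ is a Cantor relation.

**Step 6: the remaining properties.**

(1) We have $H_k(\mathcal G_n)=\bigoplus_vH_k(\Gamma_v)$, and the entries of the connecting map are the maps induced by the links. For $k=0$ this is the incidence matrix of the diagram. In positive degrees, trivial edges and marker links contribute zero. So for $k=1$ the connecting map is the composite
$$H_1(\mathcal G_n)\to J_n\to J_{n+1}\to H_1(\mathcal G_{n+1})$$
of the projection, the given map and the inclusion. For $k\ge2$ it is zero. Now apply Lemma 4.1.

(2) If $x$ has infinitely many trivial edges, every arrow with source $x$ lies in $\mathcal R$. For $\mu\in M(\mathcal R)$, finite paths with the same endpoint have cylinders of equal measure. So any $k$ specified edges of a path are all reserved with probability at most $2^{-k}$. Hence almost every path has infinitely many trivial edges. The paths that use only unreserved edges form an uncountable set, and their $\mathcal R$-orbits are orbits of every $\mathcal H_\omega$.

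(4) Fix $x_1\in X_{1,z_1}$ and let $g$ generate $\Gamma_{z_1}=\mathbb Z$. The arrow $(x_1,g,x_1)$ gives a bisection whose source and range are the cylinder of $x_1$. By $(*)$, a path in this cylinder that takes $n$ marker edges and then a trivial edge has least period $\omega_1\cdots\omega_n$. Every other path in the cylinder uses only marker edges and is not periodic.

(5) The group $\mathbb Z^{d_n}$ acts by bisections on the cylinder of a point of $X_{n,z_n}$. By $(*)$, it acts freely on the orbit of a path that continues with marker edges only. Suppose that $\operatorname{dad}(\mathcal H_\omega)\le e$. Apply the definition to the arrows that come from the ball of radius $R$ in $\mathbb Z^{d_n}$, and restrict to this orbit. We get a cover of $\mathbb Z^{d_n}$ by $e+1$ sets whose $R$-connected components have uniformly bounded size. Hence $e\ge\operatorname{asdim}\mathbb Z^{d_n}=d_n$ for all $n$. So $\operatorname{dad}(\mathcal H_\omega)\ge d$.

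Now let $d$ be finite and $J$ torsion-free. Every vertex group is then free abelian of rank at most $d$. A compact set $C\subset\mathcal H_\omega$ is covered by the bisections coming from finitely many arrows of one $\mathcal G_n$. Therefore $\sup_x|C^kx|=O(k^d)$. By [AB, Theorem A], a principal ample groupoid with local polynomial growth of degree at most $d$ has $\operatorname{dad}\le d$. ∎

## 7. Prescribing $H_0$

Let $\mathcal L$ be a groupoid on a Cantor set, and let $y\ne y'$ be units. A *bridge* from $y$ to $y'$ is a homeomorphism $\varphi:U\to V$ between clopen sets such that $\varphi(y)=y'$ and, near each point of $U\setminus\{y\}$, the map $\varphi$ is given by a bisection of $\mathcal L$. Its *index* is $[U]-[V]\in H_0(\mathcal L)$.

**Lemma 7.1.** *Let $\mathcal L$ be a Cantor relation for which $S(\mathcal L)\to H_0(\mathcal L)$ is injective. Let $f\in H_0(\mathcal L)$ satisfy $S(\mathcal L)\pm f\subset S(\mathcal L)$. Then any two distinct points $y,y'$ are joined by a bridge of index $f$.*

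*Proof.* We first show that any neighbourhoods of $y$ and $y'$ contain clopen neighbourhoods $U$ and $V$ with $[U]-[V]=f$.

Inside the given neighbourhoods choose nonempty clopen sets $U'\not\ni y$ and $V'\not\ni y'$, respectively. By minimality, sufficiently small clopen neighbourhoods $U''$ of $y$ and $V''$ of $y'$ have the following properties:

- $U''$ is disjoint from $U'$ and is equivalent to a subset $B\subset V'$;
- $V''$ is disjoint from $V'$ and is equivalent to a proper subset of $U'$.

Both terms on the right of
$$[U']=([V'']+f)+([U']-[V'']-f)$$
lie in $S(\mathcal L)$. By injectivity the equation holds in $S(\mathcal L)$, so $U'$ contains a clopen set $B'$ of class $[V'']+f$. Take $U=U''\sqcup B'$ and $V=V''\sqcup B$.

Repeating this, we get strictly decreasing clopen neighbourhood bases $(U_k)$ at $y$ and $(V_k)$ at $y'$ with $[U_k]-[V_k]=f$. The nonempty sets $U_k\setminus U_{k+1}$ and $V_k\setminus V_{k+1}$ have the same class, so a bisection maps the first onto the second. Combine these maps and put $\varphi(y)=y'$. Since $\varphi(U_k)=V_k$ for all $k$, the result is a homeomorphism $U_1\to V_1$. ∎

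**Proposition 7.2.** *Let $\mathcal H$ be a Cantor relation. Let $(\varphi_i)_{i\in I}$ be a countable family of bridges, where $\varphi_i$ goes from $y_i$ to $y_i'$ and has index $f_i$. Suppose that all the points $y_i,y_i'$ lie in pairwise distinct orbits, and that the $f_i$ are linearly independent over $\mathbb Z$. Let $\mathcal G$ be the groupoid of germs generated by $\mathcal H$ and the $\varphi_i$.*

*Then $\mathcal G$ is a Cantor relation that contains $\mathcal H$ as an open subgroupoid, and $\mathcal G\setminus\mathcal H$ is countable. The inclusion induces isomorphisms*
$$H_0(\mathcal H)/\langle f_i:i\in I\rangle\cong H_0(\mathcal G),\qquad H_k(\mathcal H)\cong H_k(\mathcal G)\quad(k\ge1).$$

*Proof.* Since $\mathcal H$ is principal, it is the groupoid of germs of its own bisections. So it is an open subgroupoid of $\mathcal G$, and $\mathcal G$ is minimal. Let $\gamma_i$ be the germ of $\varphi_i$ at $y_i$. Let $O_i$ and $O_i'$ be the $\mathcal H$-orbits of $y_i$ and $y_i'$.

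Algebraically, $\mathcal G$ is generated by $\mathcal H$ and the $\gamma_i$. Suppose that a product $\gamma_j^{\pm1}h\gamma_i^{\pm1}$ with $h\in\mathcal H$ is defined. Because the orbits are distinct, $i=j$, the exponents are opposite, and $h$ is isotropy. So the product is a unit. It follows that
$$\mathcal G=\mathcal H\sqcup\bigsqcup_i\bigl(\mathcal H\gamma_i\mathcal H\sqcup\mathcal H\gamma_i^{-1}\mathcal H\bigr).$$
Thus $\mathcal G$ is principal, and hence Hausdorff. As an equivalence relation, it is obtained from $\mathcal H$ by merging $O_i$ with $O_i'$ for each $i$.

An étale groupoid is amenable if it is amenable with respect to every quasi-invariant measure [AR, Theorem 3.3.7]. Split such a measure along the countable invariant set $O=\bigcup_i(O_i\cup O'_i)$. Off $O$, the relation $\mathcal G$ equals the amenable relation $\mathcal H$. On $O$ it is an equivalence relation on a countable set, so it is amenable there too. Hence $\mathcal G$ is a Cantor relation.

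Each arrow $g\in\mathcal G$ lies in a bisection all of whose other elements belong to $\mathcal H$. So $\mathcal G^{(k)}\setminus\mathcal H^{(k)}$ is closed and discrete. The quotient complex
$$C_c(\mathcal G^{(k)},\mathbb Z)/C_c(\mathcal H^{(k)},\mathbb Z)$$
is therefore free abelian on this set. Its basis consists of the tuples $(x_0,\dots,x_k)$ that lie in some $O_i\cup O_i'$ and meet both parts. The boundary is the usual simplicial one.

The complex of all tuples in a nonempty set has the homology of a point. So the homology of the $i$-th summand of the quotient is that of a contractible space relative to two disjoint contractible subspaces. It is $\mathbb Z$ in degree one, generated by $\gamma_i$, and zero in all other degrees.

The chain $\gamma_i$ lifts to the indicator function of the bisection of germs of $\varphi_i$. The boundary of this lift has class $\pm f_i$. The long exact sequence now gives isomorphisms in degrees $k\ge2$, together with
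$$0\to H_1(\mathcal H)\to H_1(\mathcal G)\to\bigoplus_I\mathbb Z\xrightarrow{\ e_i\mapsto\pm f_i\ }H_0(\mathcal H)\to H_0(\mathcal G)\to0.$$
The labelled map is injective by hypothesis, which completes the proof. ∎

## 8. Proofs of the main theorems

**Proof of Theorem A.** The implication (2)⇒(1) is (Q1), and (1)⇒(3) was proved in Section 3. Assume (3).

*Choice of a dimension group.* We choose a countable noncyclic simple dimension group $(\Delta,u)$ and a surjective homomorphism $\pi:\Delta\to K_0(A)$ such that $\pi(u)=[1_A]$ and $N=\ker\pi$ is free abelian.

Suppose first that $A$ is stably finite. If $K_0(A)$ is torsion-free, let $\Delta=K_0(A)$. Otherwise let $\Delta$ be a countable free abelian group that maps onto $K_0(A)$. Choose $u\in\pi^{-1}([1_A])$ and put
$$\Delta^+=\{0\}\cup\{g:\rho(\pi(g))\text{ is strictly positive on }T(A)\}.$$
By (Q2), $\rho\pi$ has dense range in $\operatorname{Aff}T(A)$, and $T(A)$ is a Choquet simplex. A torsion-free group ordered in this way is a noncyclic simple dimension group with state space $T(A)$; see [EHS] or [Go, Chapter 14]. In this case let $\mathcal Q$ be the one-point groupoid.

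Suppose instead that $A$ is purely infinite. Let $\Delta\subset\mathbb R$ be a free abelian group of countably infinite rank with a basis containing $u=1$. Give it the order of $\mathbb R$, and choose any surjection $\pi$ with $\pi(u)=[1_A]$. In this case let $\mathcal Q=\mathcal P$, the relation from Proposition 5.1.

*Construction.* Apply Proposition 6.3 to $(\Delta,u)$, to $J=K_1(A)$ and to any $d$. Put $\mathcal L=\mathcal Q\times\mathcal R$, an open subgroupoid of $\mathcal Q\times\mathcal H_\omega$. By (Q5), the factor $\mathcal Q$ does not change homology.

In the finite case $S(\mathcal L)=\Delta^+\setminus\{0\}$. In the infinite case $S(\mathcal L)=\Delta$, by Lemma 2.1. In both cases $S(\mathcal L)+N=S(\mathcal L)$.

Choose a basis $(f_i)$ of $N$. By Proposition 6.3(2), we can choose points $y_i,y_i'$ that lie in pairwise distinct orbits of $\mathcal Q\times\mathcal H_\omega$ for all $\omega$ at once. Lemma 7.1, applied to $\mathcal L$, gives bridges $\varphi_i$ from $y_i$ to $y_i'$ of index $f_i$. They do not depend on $\omega$. Adjoin them to $\mathcal Q\times\mathcal H_\omega$. By Proposition 7.2, the result is a Cantor relation $\mathcal G_\omega$ with
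$$H_0(\mathcal G_\omega)=\Delta/N\cong K_0(A),\qquad H_1(\mathcal G_\omega)\cong K_1(A),\qquad H_k(\mathcal G_\omega)=0\quad(k\ge2).$$
The class of the unit space corresponds to $[1_A]$. By (Q4), the algebra $A_\omega=C^*_r(\mathcal G_\omega)$ has the same $(K_0,[1],K_1)$ as $A$.

*The purely infinite case.* Here $\mathcal G_\omega$ contains $\mathcal L$ and has the same unit space, so it is purely infinite. By Proposition 3.2, $A_\omega$ is classifiable. It has no traces, so $A_\omega\cong A$ by (Q2).

*The stably finite case.* Measures in $M(\mathcal R)$ have no atoms, and $\mathcal G_\omega\setminus\mathcal H_\omega$ is countable. By Proposition 6.3(2), the set $s(\mathcal G_\omega\setminus\mathcal R)$ is therefore null for all of them. So $M(\mathcal G_\omega)=M(\mathcal R)$. This is the state space of $(\Delta,u)$, which is $T(A)$.

If $\mu$ corresponds to $\tau\in T(A)$, then $\mu(U)=\rho(\pi[U])(\tau)$ for every clopen $U$. Hence the resulting affine homeomorphism $T(A_\omega)\cong T(A)$ respects the pairings with $K_0$.

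It remains to check conditions (a) and (b) of Proposition 3.2. Write $\mathcal R$ as an increasing union of compact open subgroupoids $\mathcal R_m\supset X$. For compact open $C\subset\mathcal G_\omega$, the clopen sets $s(C\setminus\mathcal R_m)$ decrease to $s(C\setminus\mathcal R)$, which is null for every invariant measure. Dini's theorem gives $\|s(C\setminus\mathcal R_m)\|\to0$, which is (a). If $\|U\|<\min_\mu\mu(V)$, then $[V]-[U]\in\Delta^+$, so $U\precsim V$ already in $\mathcal R$. This is (b).

Thus $A_\omega$ is classifiable, and $A_\omega\cong A$ by (Q2). ∎

**Proof of Theorem B.** Let $D_\omega$ be the image of the canonical diagonal under an isomorphism $A_\omega\cong A$. Statement (3) was proved above. Statement (1) follows from Proposition 6.3(3), since the bridges do not depend on $\omega$.

Suppose that $D_{\omega'}$ is conjugate to $D_\omega$. Then $\mathcal G_{\omega'}\cong\mathcal G_\omega$ by (Q1). Taking the product of $\mathcal Q^{(0)}$ with the bisection in Proposition 6.3(4), we see that $\mathcal G_{\omega'}$, and hence $\mathcal G_\omega$, has a bisection with period set $\{\omega'_1\cdots\omega'_n:n\ge0\}$. This set determines $\omega'$. Since $\mathcal G_\omega$ has only countably many bisections, (2) follows.

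So the family contains continuum many conjugacy classes. By (1) and Kolmogorov's zero–one law, a Borel function of $\omega$ that is a conjugacy invariant is constant on a set of full measure for the uniform product measure. That set is uncountable, so by (2) the invariant is not complete. ∎

**Proof of Theorem C.** Here $N=0$ and $\mathcal Q$ is a point, so $\mathcal G_\omega=\mathcal H_\omega$. This groupoid has dynamic asymptotic dimension $d$ by Proposition 6.3(5). By [LLW, Theorem E], diagonal dimension is at least dynamic asymptotic dimension. It remains to prove the upper bound when $d$ is finite.

By the definition in [LLW], we must approximate the identity of $A_\omega$ pointwise by composites
$$A_\omega\xrightarrow{\ \psi\ }Q_0\oplus\dots\oplus Q_d\xrightarrow{\ \phi\ }A_\omega$$
with the $Q_i$ finite-dimensional. The map $\psi$ must be completely positive and contractive, and must send $C(X)$ into the diagonal matrices. Each $\phi|_{Q_i}$ must be completely positive, contractive and of order zero, and must send matrix units to normalisers of $C(X)$.

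Let $F$ be a finite set of contractions supported in bisections. Let $C=C^{-1}\supset X$ be a compact open set containing their supports. By [GWY, Proposition 7.1], the cover $U_0,\dots,U_d$ in the definition of $\operatorname{dad}$ can be chosen together with continuous functions $h_i:X\to[0,1]$ supported in $U_i$, such that $\sum_i h_i^2=1$ and $|h_i(r(g))-h_i(s(g))|<\varepsilon$ for $g\in C$. Then
$$\Bigl\|b-\sum_ih_ibh_i\Bigr\|\le(d+1)\varepsilon\qquad(b\in F).$$

Shrink each $U_i$ to a clopen set that still contains the support of $h_i$. Let $\mathcal K_i$ be the subgroupoid generated by $X$ and $\{g\in C:s(g),r(g)\in U_i\}$. It has uniformly finite orbits, so it is a finite power of its generating set. Hence it is compact and open, and $h_ibh_i\in C^*_r(\mathcal K_i)$ for $b\in F$.

As in Proposition 3.2, decompose $\mathcal K_i$ into towers with small bases, and let $Q_i\subset C_r^*(\mathcal K_i)$ be the algebra of constant functions. Evaluation at one point of each base is a \*-homomorphism $C^*_r(\mathcal K_i)\to Q_i$. It sends $C(X)$ to the diagonal matrices. If the bases are small enough, it moves each $h_ibh_i$ by less than $\varepsilon$. By Arveson's theorem it extends to a unital completely positive map $E_i:A_\omega\to Q_i$.

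Put $\psi(b)=(E_i(h_ibh_i))_i$, and let $\phi$ be the sum of the inclusions. These maps have the required form, and $\|\phi\psi(b)-b\|\le2(d+1)\varepsilon$ for $b\in F$. ∎

**Corollary 8.1.** *A simple, separable, nuclear, non-elementary C\*-algebra $A$ has a C\*-diagonal with totally disconnected spectrum if and only if it is $\mathcal Z$-stable, satisfies the UCT and has real rank zero.*

*Proof.* The three properties are invariant under stable isomorphism. Suppose that $D\subset A$ is such a diagonal and that $0\neq p\in D$ is a projection. Then $pD\subset pAp$ is a diagonal. Its spectrum has no isolated point, since such a point would give a minimal projection in $A$. So Theorem A applies to $pAp$.

For the converse we may assume that $A$ is non-unital. Choose a nonzero projection $p\in A$, and write $pAp=C^*_r(\mathcal G)$ with $\mathcal G$ as constructed above. Then $A$ is a hereditary subalgebra of $pAp\otimes\mathbb K$. It has an approximate unit $q_1+\dots+q_n$, where the $q_n$ are nonzero orthogonal projections.

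By construction, each class $[q_n]$ is represented by a nonempty compact open set $U_n\subset\mathcal G^{(0)}\times\mathbb N$. We may take these sets to be disjoint. The algebra $pAp$ is purely infinite or has stable rank one [Rø], so $q_n$ is equivalent to $1_{U_n}$. These equivalences identify $A$ with the C\*-algebra of the restriction of $\mathcal G\times(\mathbb N\times\mathbb N)$ to $\bigcup_nU_n$. This is a principal étale groupoid with totally disconnected unit space. ∎

## References

[AB] A. Austad, C. Bönicke, *Polynomial growth and dynamic asymptotic dimension*, arXiv:2611.21133.

[ABBL] P. Ara, C. Bönicke, J. Bosa, K. Li, *Strict comparison for C\*-algebras arising from almost finite groupoids*, Banach J. Math. Anal. 14 (2020).

[ALT] M. F. Ala, H.-C. Liao, A. Tikuisis, *Étale equivalence relations with certain prescribed torsion in their homology*, arXiv:2504.17914.

[AR] C. Anantharaman-Delaroche, J. Renault, *Amenable groupoids*, Monogr. Enseign. Math. 36, 2000.

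[BDGW] C. Bönicke, C. Dell'Aiera, J. Gabe, R. Willett, *Dynamic asymptotic dimension and Matui's HK conjecture*, Proc. Lond. Math. Soc. 126 (2023).

[BL] S. Barlak, X. Li, *Cartan subalgebras and the UCT problem*, Adv. Math. 316 (2017).

[CGSTW] J. Carrión, J. Gabe, C. Schafhauser, A. Tikuisis, S. White, *Classifying \*-homomorphisms I: Unital simple nuclear C\*-algebras*, arXiv:2307.06480.

[DPS] R. Deeley, I. Putnam, K. Strung, *Classifiable C\*-algebras from minimal $\mathbb Z$-actions and their orbit-breaking subalgebras*, arXiv:2012.10947.

[EHS] E. Effros, D. Handelman, C.-L. Shen, *Dimension groups and their affine representations*, Amer. J. Math. 102 (1980).

[ES1] S. Evington, P. Sibbel, *C\*-diagonals with Cantor spectrum in Cuntz algebras*, J. Funct. Anal. 290 (2026).

[ES2] S. Evington, P. Sibbel, *Every classifiable simple C\*-algebra has a C\*-diagonal*, arXiv:2611.04648.

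[ET] G. Elek, Á. Timár, *The almost finite–purely infinite dichotomy for minimal amenable ample groupoids*, arXiv:2610.06713.

[Go] K. Goodearl, *Partially ordered abelian groups with interpolation*, Amer. Math. Soc., 1986.

[GWY] E. Guentner, R. Willett, G. Yu, *Dynamic asymptotic dimension: relation to dynamics, topology, coarse geometry, and C\*-algebras*, Math. Ann. 367 (2017).

[HO] I. Hirshberg, J. Orovitz, *Tracially $\mathcal Z$-absorbing C\*-algebras*, J. Funct. Anal. 265 (2013).

[Ke] D. Kerr, *Dimension, comparison, and almost finiteness*, J. Eur. Math. Soc. 22 (2020).

[Ku] A. Kumjian, *On C\*-diagonals*, Canad. J. Math. 38 (1986).

[KW] G. Kopsacheilis, W. Winter, *Paper-folding models for the CAR algebra*, arXiv preprint, August 2025.

[Li] X. Li, *Every classifiable simple C\*-algebra has a Cartan subalgebra*, Invent. Math. 219 (2020).

[LLW] K. Li, H.-C. Liao, W. Winter, *The diagonal dimension of sub-C\*-algebras*, arXiv:2303.16762.

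[M1] H. Matui, *Homology and topological full groups of étale groupoids on totally disconnected spaces*, Proc. Lond. Math. Soc. 104 (2012).

[M2] H. Matui, *Étale groupoids arising from products of shifts of finite type*, Adv. Math. 303 (2016).

[M3] H. Matui, *Long exact sequences of homology groups of étale groupoids*, Discrete Contin. Dyn. Syst. 42 (2022).

[MW] X. Ma, J. Wu, *Almost elementariness and fiberwise amenability for étale groupoids*, arXiv:2011.01182.

[Ne] V. Nekrashevych, *Self-similar groups*, Amer. Math. Soc., 2005.

[NO] P. Nyland, E. Ortega, *Matui's AH conjecture for graph groupoids*, arXiv:2003.14055.

[P1] I. Putnam, *On the K-theory of C\*-algebras of principal groupoids*, Rocky Mountain J. Math. 28 (1998).

[P2] I. Putnam, *Some classifiable groupoid C\*-algebras with prescribed K-theory*, Math. Ann. 370 (2018).

[PY] V. Proietti, M. Yamashita, *Homology and K-theory of dynamical systems I. Torsion-free ample groupoids*, Ergodic Theory Dynam. Systems 42 (2022).

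[Re] J. Renault, *Cartan subalgebras in C\*-algebras*, Irish Math. Soc. Bull. 61 (2008).

[Rø] M. Rørdam, *The stable and the real rank of $\mathcal Z$-absorbing C\*-algebras*, Internat. J. Math. 15 (2004).

[STW] C. Schafhauser, A. Tikuisis, S. White, *Nuclear C\*-algebras: 99 problems*, arXiv preprint, 2025.

[Su] Y. Suzuki, *Amenable minimal Cantor systems of free groups arising from diagonal actions*, arXiv:1312.7098.

[SW] P. Sibbel, W. Winter, *A Cantor spectrum diagonal in $\mathcal O_2$*, arXiv preprint, 2024.

[Ta] T. Takeishi, *On nuclearity of C\*-algebras of Fell bundles over étale groupoids*, Publ. Res. Inst. Math. Sci. 50 (2014).

[Tu] J.-L. Tu, *La conjecture de Baum–Connes pour les feuilletages moyennables*, K-Theory 17 (1999).
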